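\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\tr}{\operatorname{tr}}

\title{Three-wise correlations and removal lemmas\\ for tensor powers of ternary relations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The $n$th tensor power of a relation $R\subseteq\Omega_1\times\Omega_2\times\Omega_3$ consists of the triples of words which lie in $R$ letter by letter. We prove two structure theorems for such powers, with $R$ finite and equipped with an arbitrary distribution of full support.

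First, we describe the bounded functions which have a large three-wise correlation. For indecomposable $R$, the first function correlates with a product function times two functions which are noise stable once the information shared with the second, respectively the third, word is fixed. This removes the assumption of pairwise connectivity from the inverse theorem of Bhangale, Khot, Liu, and Minzer (2024).

Second, we show that three functions which map almost all of $R^n$ into a target relation are close to three functions which map all of $R^n$ into it. This proves the conjecture of Alekseev and Filmus (2025) on approximate polymorphisms for all ternary predicates over all finite alphabets. It also gives one removal lemma which contains those of Ruzsa and Szemer\'edi and of Friedgut and Regev, as well as a triangle removal lemma for the sparse graphs $K_t^n$.
\end{abstract}

\maketitle

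\section{Introduction}

\subsection{Three-wise correlations}

Fix finite sets $\Omega_1,\Omega_2,\Omega_3$ and a distribution $P$ on their product. Let $R$ be its support and let $\mu_1,\mu_2,\mu_3$ be its marginals, which we assume have full support. We call $z=(y_1,y_2,y_3)\in R^n$ an \emph{edge}, and the words $y_i\in\Omega_i^n$ its \emph{vertices}. Many questions about $R^n$ reduce to the following one. Which bounded functions can have a large correlation
\[
\E_{z\sim P^n}\big[f_1(y_1)f_2(y_2)f_3(y_3)\big]\,?
\]

The answer depends on the information which the vertices share. A \emph{label} on a finite probability space is a function on it, and we apply labels to words letter by letter. The \emph{common part} $e\wedge e'$ of two labels sends a letter to its component in the graph which joins letters agreeing in $e$ or in $e'$. On $R$ we have the labels
\[
a=y_1\wedge y_3,\qquad b=y_1\wedge y_2,\qquad c=y_2\wedge y_3 .
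\]
Thus $a$ and $b$ are also labels on $\Omega_1$. We say that $P$ is \emph{pairwise connected} if $a,b,c$ are all constant, and \emph{indecomposable} if $y_1\wedge y_2\wedge y_3$ is constant. Every $P$ is a mixture of indecomposable distributions on disjoint alphabets.

Bhangale, Khot, Liu, and Minzer \cite{BKLM24} answered the question for pairwise connected $P$. Their theorem says nothing about the triangles of a graph $G$, where $\Omega_i$ is the set of oriented edges of $G$ and $a,b,c$ are the corners of the triangle. Nor does it apply to restricted corners $((x,y),(x+d,y),(x,y+d))$ with $x,y\in\mathbb F_p$ and $d\in\{0,1\}$.

For a label $e$, let $T^e_\delta$ be the noise operator which resamples each letter with probability $\delta$, conditioned on keeping its label. A \emph{product function} is a function $\chi(y)=\prod_j\chi_j(y_j)$ with $|\chi_j|\equiv1$.

\begin{thm}\label{thm:inverse}
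Let $P$ be indecomposable. For every $\epsilon>0$ there is $\delta>0$ such that the following holds for all $n$. If $f_i:\Omega_i^n\to\mathbb C$ are $1$-bounded and $|\E[f_1(y_1)f_2(y_2)f_3(y_3)]|\ge\epsilon$, then there are a product function $\chi$ and $1$-bounded functions $u,v$ on $\Omega_1^n$ with
\[
\big|\E_{\mu_1^n}\big[f_1\cdot\chi\cdot T^a_\delta u\cdot T^b_\delta v\big]\big|\ge\delta .
\]
\end{thm}

The factor $T^a_\delta u$ may be any function of the word $a$. It may also be a low-degree function of the rest of the word, with coefficients which depend arbitrarily on $a$. An example is the letter at a position $j(a)$ computed from $a$.

\subsection{Removal and stability}

Let $K_t^n$ be the $n$th tensor power of the clique on $t\ge3$ vertices. Its independent sets of nearly maximum size are close to sets determined by one coordinate \cite{ADFS04}, and the optimal exponent in this statement was found in \cite{Bra17}. Dinur, Friedgut, and Regev \cite{DFR08} described the independent sets of every positive density. Friedgut and Regev \cite{FR18} then proved a removal lemma: a set which spans few edges of a power of a connected non-bipartite graph is close to an independent set. Our main result is the corresponding statement for every ternary relation, in a form which repairs arbitrary colorings.

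\begin{thm}\label{thm:repair}
Let $P$ be any distribution as above, and let $Q\subseteq W_1\times W_2\times W_3$ be a finite relation. For every $\epsilon>0$ there is $\delta>0$ such that the following holds for all $n$. Suppose that $f_i:\Omega_i^n\to W_i$ satisfy
\[
\Pr_{z\sim P^n}\big[(f_1(y_1),f_2(y_2),f_3(y_3))\in Q\big]\ge1-\delta .
\]
Then there are $g_i:\Omega_i^n\to W_i$ with $\mu_i^n(f_i\ne g_i)\le\epsilon$ such that $(g_1(y_1),g_2(y_2),g_3(y_3))\in Q$ for \emph{every} edge of $R^n$.
\end{thm}

For $Q=R$, this says that approximate generalized polymorphisms are close to exact ones. Alekseev and Filmus \cite{AF25} proved such a statement for Boolean predicates, and for predicates in which every coordinate is flexible. They conjectured it for all finite alphabets. Theorem~\ref{thm:repair} settles their conjecture in arity three. Taking $Q=\{0,1\}^3\setminus\{(1,1,1)\}$ gives a removal lemma.

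\begin{cor}\label{cor:removal}
For every $P$ and $\epsilon>0$ there is $\delta>0$ such that the following holds for all $n$. If $P^n(A_1\times A_2\times A_3)\le\delta$, then one can delete a set of $\mu_i^n$-measure at most $\epsilon$ from each $A_i$ so that no edge of $R^n$ remains in $A_1\times A_2\times A_3$.
\end{cor}

With $|\Omega_3|=1$ this contains the lemma of Friedgut and Regev. For the equation $y_1+y_2+y_3=0$ in a finite abelian group $G$ it is Green's removal lemma \cite{Gre05} in $G^n$. For the triangles of $K_{2,2,2}$ it is the triangle removal lemma \cite{RS78}, so $\delta$ cannot be polynomial in $\epsilon$ in general. For the triangles of $K_t$ we obtain the following.

\begin{cor}\label{cor:clique}
For all $t\ge3$ and $\epsilon>0$ there is $\delta>0$ such that the following holds for all $n$. A subgraph of $K_t^n$ which contains at most a $\delta$ fraction of the triangles of $K_t^n$ can be made triangle-free by deleting at most an $\epsilon$ fraction of the edges of $K_t^n$.
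\end{cor}

The graph $K_t^n$ has $N=t^n$ vertices and degree $N^{1-1/\eta(t)}$, where $\eta(t)=\frac{\log t}{\log t-\log(t-1)}$ is the isoperimetric exponent of \cite{Bra17}. It has an eigenvalue of absolute value $\frac1{t-1}$ times the degree. It is therefore polynomially sparse, and far from the pseudorandom graphs covered by \cite{CFZ14}.

\begin{rem}
Our proofs use ultraproducts and give no explicit bounds. We do not prove the conjecture of \cite{AF25} in arity four or more, where higher-order phases occur.
\end{rem}

\subsubsection{Related work}

Independent sets in tensor powers of hypergraphs were studied by spectral methods in \cite{FGL21}. The analysis of three-wise correlations through abelian embeddings was developed in \cite{BKM24,BKLM24}, and we use the main theorem of \cite{BKLM24} as a black box. Arguments which treat product functions and low-degree functions together appear in the mixed invariance principle of \cite{BKM25} and in the counting lemma of \cite{BKLM26}.

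Multiplying a function along a walk is related to the path trick of \cite{BKM24}. The new point in Section~\ref{sec:walk} is that the end of the walk can be made \emph{exactly} independent of its start without losing the correlation. The decomposition of polynomials into asymptotically Gaussian pieces is a form of the one due to De and Servedio \cite{DS14}. Proving removal lemmas in an ultraproduct follows Elek and Szegedy \cite{ES12}.

\subsection{Paper organization}

Section~\ref{sec:inverse} contains the proof of Theorem~\ref{thm:inverse}. Section~\ref{sec:repair} deduces Theorem~\ref{thm:repair} and its corollaries. Two technical lemmas, one on noise operators and one on low-degree polynomials, are proved in Appendices~\ref{app:two} and~\ref{app:spread}.

\section{The inverse theorem}\label{sec:inverse}

\subsection{Noise-stable functions}

We fix a nonprincipal ultrafilter and work in ultraproducts of spaces $\prod_{j\le n_k}(\Sigma_j,\mu_j)$, with their Loeb measures. The factors may differ, but they always come from a fixed finite list. See \cite{ES12} for the basic facts, including Fubini's theorem. An \emph{internal} object is a sequence of finite objects. A bounded measurable function is almost everywhere the standard part of a bounded internal function, and we use one symbol for both. We take standard parts of expectations without comment. Thus a positive quantity is one which is bounded away from zero along the ultrafilter.

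Let $e$ be a label. Given the word $e(y)$, the letters of $y$ are independent, so there is an Efron--Stein decomposition by \emph{$e$-degree}. The operator $T^e_\delta$ multiplies the part of $e$-degree $d$ by $(1-\delta)^d$. As $\delta\to0$ it converges strongly to the projection onto
\[
\cI(e):=\{h\in L^2:\langle h,T^e_\delta h\rangle\to\|h\|_2^2\},
\]
which is the closure of the functions of bounded $e$-degree. The condition says that $\E|h(y)-h(y')|^2\to0$ for a noisy copy $y'$ of $y$, and this is preserved by Lipschitz maps of finitely many functions. Hence $\cI(e)$ is the $L^2$ space of a $\sigma$-algebra, which we denote by the same symbol.

The space $\cI(e)$ contains all functions of the word $e(y)$, and it is preserved by pulling back along measure-preserving maps of the alphabet. If $e$ is a function of $e'$, then $T^e_\delta\le T^{e'}_\delta$ as operators, so $\cI(e)\subseteq\cI(e')$. We write $\cN$ for $\cI(e)$ when $e$ is constant. It contains every bounded function of finite total influence.

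Product functions are always internal. We call $\chi=\prod_j\chi_j$ \emph{small} if $\sum_j\|\chi_j-1\|_\infty^2$ is finite. A small product function has finite total influence, so it lies in $\cN$.

\begin{lem}\label{lem:two}
Let $h\in\cI(e)$ and $h'\in\cI(e')$ be bounded.
\begin{enumerate}
\item[(a)] $\E[h\mid\cI(e')]\in\cI(e\wedge e')$.
\item[(b)] If $\chi$ is a product function and $\E[\chi hh']\neq0$, then, factor by factor, $\chi$ is a product function of $e$, times a product function of $e'$, times a small product function.
\end{enumerate}
\end{lem}

The proof is in Appendix~\ref{app:two}.

\subsection{Box forms}

Let $\ell,r$ be labels on $(\Sigma,\mu)$, and let $f$ be real and $1$-bounded. Choose disjoint random sets $\alpha,\beta$ of coordinates, putting each coordinate independently in $\alpha$ with probability $\theta$ and in $\beta$ with probability $\theta'$. Resample a random word $y$ on $\alpha$ keeping $\ell$, and on $\beta$ keeping $r$. Define
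\[
\Box_{\theta,\theta'}(f):=\E\big[f(y)f(y^\alpha)f(y^\beta)f(y^{\alpha\beta})\big],
\]
where the superscripts show which resamplings are applied. For fixed $\alpha,\beta$, this is the squared norm of a conditional expectation of $f(y)f(y^\beta)$. It therefore increases when $\alpha$ shrinks or when $\ell$ is refined, and likewise for $\beta$ and $r$. So $\Box_{\theta,\theta'}(f)$ has a limit as $\theta,\theta'\to0$. We say that $f$ is \emph{$(\ell,r)$-structured} if this limit is positive.

An \emph{averaging kernel} on $\Sigma$ samples an auxiliary variable jointly with the letter, and then resamples the letter given that variable. For two such kernels define $\Box(f;K,K')$ as above, but with $\alpha$ a uniformly random set, $\beta$ its complement, and $K$, $K'$ used for the two resamplings.

\begin{claim}\label{claim:dominate}
Suppose that the communicating classes of $K$ and $K'$ are the classes of $\ell$ and $r$, respectively. If $\Box(f;K,K')>0$, then $f$ is $(\ell,r)$-structured.
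\end{claim}

\begin{proof}
The operator $K$ is positive semidefinite. It is the identity on functions of $\ell$ and has norm less than $1$ on their orthogonal complement. So $K\le(1-2\theta)\mathrm{Id}+2\theta\,\E[\,\cdot\mid\ell\,]$ for some $\theta>0$, and this inequality passes to tensor powers. Given the two words on $\beta$, the box form is $\langle G,K^{\otimes\alpha}G\rangle$ for some $G$, so replacing $K$ by the larger operator can only increase it. Doing the same for $K'$ gives $\Box(f;K,K')\le\Box_{\theta,\theta}(f)$.
\end{proof}

We use the following result in the case of constant labels.

\begin{thm}[{\cite[Theorem 1]{BKLM24}}]\label{thm:BKLM}
Let $P$ be pairwise connected. For every $\epsilon>0$ there are $d$ and $\delta>0$ such that the following holds for all $n$. If $1$-bounded $f_1,f_2,f_3$ have correlation at least $\epsilon$ in absolute value, then $|\langle f_1,h\chi\rangle|\ge\delta$ for some product function $\chi$ and some $h$ of degree at most $d$ with $\|h\|_2\le1$.
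\end{thm}

\begin{claim}\label{claim:base}
If $f$ is structured for two constant labels, then $\E[f\chi h]\ne0$ for some product function $\chi$ and some bounded $h\in\cN$. The factors of the space need not be identical.
\end{claim}

\begin{proof}
Suppose first that they are identical. Then $\Box_{\theta,\theta}(f)$ is a correlation of $f$, $f$ and $f\otimes f$ on the triple $(y,\,y^\alpha,\,(y^\beta,y^{\alpha\beta}))$. One letter of this triple has support
\[
\{(x,x',(x,x'))\}\cup\{(x,x,(x',x'))\},\qquad x,x'\in\Sigma,
\]
which is pairwise connected. Apply Theorem~\ref{thm:BKLM}, and truncate $h$ at a large finite height. The truncation has finite total influence, so it lies in $\cN$.

In general, replace every factor by the product of all the spaces on the list, and let $f$ ignore the added components. Apply the first case, and then fix the added components to suitable values.
\end{proof}

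\subsection{Making an endpoint independent}\label{sec:walk}

Suppose that $\ell\wedge r$ is constant. We regard $\Sigma$ as the edge set of a connected bipartite multigraph, in which $s$ joins $\ell(s)$ to $r(s)$. A \emph{walk} is a sequence $v_0,s_0,v_1,\dots,s_{L-1},v_L$ in this graph with $v_0=r(s_0)$ and $v_1=\ell(s_0)$. Backtracking is allowed.

\begin{lem}\label{lem:walk}
Let $f$ be $(\ell,r)$-structured. There are a finite $L$ and a distribution of full support on the walks of length $L$ such that
\begin{enumerate}
\item[(i)] $s_0$ has law $\mu$, and $v_L$ is independent of $s_0$;
\item[(ii)] on the power of this distribution, $\Psi:=\prod_{m<L}f(s_m)$ is $(v_0,v_L)$-structured.
\end{enumerate}
\end{lem}

\begin{proof}
We argue with the finite spaces. All constants are independent of $n$.

\emph{Step 1: a Markov law.} Fix a small $\theta>0$. Give each position $0\le m\le L$ a mode $\kappa_m\in\{\mathsf{copy},\mathsf{step},\mathsf{free}\}$. The modes form the stationary Markov chain in which each of the consecutive pairs
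\[
(\mathsf{free},\mathsf{step}),\ (\mathsf{step},\mathsf{free}),\ (\mathsf{step},\mathsf{step}),\ (\mathsf{copy},\mathsf{step}),\ (\mathsf{step},\mathsf{copy})
\]
has probability $\theta$, and $(\mathsf{copy},\mathsf{copy})$ has probability $1-5\theta$. Draw $s_0\sim\mu$. For $0<m<L$, if $\kappa_m=\mathsf{step}$, draw $s_m$ from $\mu$ conditioned on containing $v_m$. Otherwise put $s_m=s_{m-1}$. Each $s_m$ has law $\mu$ and is independent of the modes.

If $\kappa_m=\mathsf{free}$, the walk has only one edge at position $m$, and the neighboring positions are in mode $\mathsf{step}$. Call this edge $X_m$, and call its endpoint other than $v_m$ its \emph{anchor}. The \emph{skeleton} records the modes and the walk, except that each $X_m$ is replaced by its anchor. Given the skeleton, the $X_m$ are independent, and each has law $\mu$ conditioned on containing its anchor.

Let $D_m$ consist of $\kappa_m$ together with the edge at position $m$, the vertex $v_m$, or the anchor, according as the mode is $\mathsf{copy}$, $\mathsf{step}$, or $\mathsf{free}$. Given $D_m$, the parts of the skeleton on the two sides of position $m$ are independent. The rule which generates them is the same in both directions.

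Now take $n$ independent copies of this construction. From here on $X_m$ is the tuple of edges in those coordinates where $\kappa_m=\mathsf{free}$. Given the skeleton, $f(s_m)$ is a function of $X_m$ and $X_{m+1}$. Let $F_m:L^2(X_{m+1})\to L^2(X_m)$ be the integral operator with this kernel. Then $\|F_m\|_\HS\le1$, and the kernel of $F_0\cdots F_{L-1}$ is the average of $\Psi$ over $X_1,\dots,X_{L-1}$.

\emph{Step 2: the product of the operators is not negligible.} Let $B>0$ be the limit of the box forms of $f$. Put
\[
Z_0=\E[F_0F_0^*\mid D_0],\qquad Z_1=\E[F_0^*F_0\mid D_1].
\]
Then $\E\|F_0F_0^*\|_\HS^2=\Box_{\theta,\theta}(f)$. Also $\E\|Z_0\|_\HS^2$ and $\E\|Z_1\|_\HS^2$ are box forms of $f$ whose parameters are $\theta$ and $3\theta$, the probabilities of $\mathsf{free}$ and $\mathsf{step}$. All three tend to $B$ as $\theta\to0$. Since the $Z_i$ are conditional expectations, it follows that
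\[
\E\|F_0F_0^*-Z_0\|_\HS^2\to0,\qquad\E\|F_0^*F_0-Z_1\|_\HS^2\to0 .
\]
A positive semidefinite $A$ with $\tr A\le1$ has $\tr A^3\ge(\tr A^2)^2$. So we can fix $\theta$ such that
\begin{equation}\label{eq:overlap}
\E\tr(Z_0F_0Z_1F_0^*)\ge\E\tr\big((F_0F_0^*)^3\big)-B^2/4\ge B^2/2 .
\end{equation}

Consider the map $\mathcal T:Z\mapsto\E[F_0ZF_0^*\mid D_0]$. It takes operator-valued functions of $D_1$ to operator-valued functions of $D_0$, and we give both spaces the inner product $\E\tr(ZZ'^*)$. Its adjoint is the corresponding map for an edge traversed in the other direction. By (\ref{eq:overlap}), $\|\mathcal TZ_1\|\ge B^2/2$, while $\|Z_1\|\le1$. For $L=2q+2$, the Markov property and Jensen's inequality for the spectral measure of $\mathcal T^*\mathcal T$ give
\[
\E\|F_0\cdots F_{L-1}\|_\HS^2=\langle Z_1,(\mathcal T^*\mathcal T)^qZ_1\rangle\ge(B^2/2)^{2q}=:\gamma .
\]
The product has trace norm at most $1$, so $\E\|F_0\cdots F_{L-1}\|_\op\ge\gamma$ as well.

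Let $\sigma$ be the part of the skeleton belonging to the edge $s_q$, including $D_q$ and $D_{q+1}$. Write the product as $F_-F_qF_+$. Here $F_-$ depends on the left part of the skeleton and $F_+$ on the right part. We claim that there are events $\mathcal A_\sigma$ and $\mathcal B_\sigma$, about the left and right parts respectively, such that
\begin{equation}\label{eq:rectangle}
\|F_-F_qF_+\|_\op\ge\gamma/4\ \text{ on }\mathcal A_\sigma\cap\mathcal B_\sigma,\qquad\Pr[\mathcal A_\sigma\cap\mathcal B_\sigma]\ge\gamma'>0 .
\end{equation}
Indeed, let $\tau=\gamma/100$. The operator $F_q$ has at most $\tau^{-2}$ singular values exceeding $\tau$. Let $\Pi,\Pi'$ project onto the corresponding left and right singular spaces. Up to an error $\tau$, the norm in (\ref{eq:rectangle}) equals
\[
\big\|(\Pi F_-^*F_-\Pi)^{1/2}\,F_q\,(\Pi'F_+F_+^*\Pi')^{1/2}\big\|_\op .
\]
The two outer factors are contractions on spaces of bounded dimension. Divide their possible values into boundedly many cells of diameter $\tau$. For each $\sigma$, choose the most likely pair of cells among those on which the norm in (\ref{eq:rectangle}) reaches $\gamma/2$ somewhere. This proves the claim.

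\emph{Step 3: exact independence.} We modify the law in a single coordinate. Put
\[
\Delta(x,x')=\Pr[s_0=x,\ s_{L-1}=x']-\mu(x)\mu(x').
\]
Both marginals of $\Delta$ vanish. The chain $(\kappa_m,\kappa_{m+1},s_m)$, observed at every second step, is irreducible and aperiodic. Hence $\Delta\to0$ as $L\to\infty$, and given $\sigma$ the laws at the two ends tend to the stationary law.

Let $\zeta=(x,x',\pm)$ be uniformly random, and define signed measures of total mass zero by
\[
\nu_\zeta=\pm|\Sigma|\,|\Delta(x,x')|^{1/2}(\delta_x-\mu),\qquad
\nu'_\zeta=\mp\operatorname{sgn}\Delta(x,x')\,|\Sigma|\,|\Delta(x,x')|^{1/2}(\delta_{x'}-\mu).
\]
Then $\E\nu_\zeta=\E\nu'_\zeta=0$ and $\E[\nu_\zeta\otimes\nu'_\zeta]=-\Delta$. Let
\[
\psi_\zeta=\mathbf 1[\kappa_0=\kappa_1=\mathsf{copy}]\;\frac{\nu_\zeta(s_0)}{\Pr[\kappa_0=\kappa_1=\mathsf{copy},\ s_0\mid\sigma]},
\]
and define $\psi'_\zeta$ in the same way from $\nu'_\zeta$ at the other end. These are functions of the skeleton, with conditional mean zero given $\sigma$. Fix $L$ so large that $|\psi_\zeta|,|\psi'_\zeta|\le1/3$.

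The new law is as follows. Draw $\sigma$ as before, and draw $\zeta$ independently. Draw the left and right parts of the skeleton independently, with densities $1+\psi_\zeta$ and $1+\psi'_\zeta$ relative to their old laws given $\sigma$. Draw the $X_m$ as before. The support is unchanged. Given $(\sigma,\zeta)$, the laws of $s_0$ and $s_{L-1}$ have moved by $\nu_\zeta$ and $\nu'_\zeta$. So their joint law has moved by $-\Delta$, and it is now $\mu\otimes\mu$. This proves (i).

To control the operators, go back to the old law and sample $\zeta$ in each coordinate with likelihood $1+\psi_\zeta+\psi'_\zeta$. Then $\zeta$ is uniform and independent of $\sigma$. Given $(\sigma,\zeta)$, each of the two parts of the skeleton has its new law. Therefore
\[
\Pr_{\mathrm{new}}[\mathcal A_\sigma\cap\mathcal B_\sigma]
=\E\big[\Pr[\mathcal A_\sigma\mid\sigma,\zeta]\Pr[\mathcal B_\sigma\mid\sigma,\zeta]\big]
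\ge\E\big[\Pr[\mathcal A_\sigma\cap\mathcal B_\sigma\mid\sigma,\zeta]^2\big]\ge\gamma'^2 .
\]
So $\E\|F_0\cdots F_{L-1}\|_\op$ is positive under the new law too.

\emph{Step 4: the box form.} We define two averaging kernels on walks. Both first sample the skeleton given the walk. Then $K$ resamples $X_1,\dots,X_L$, while $K'$ resamples $X_0,\dots,X_{L-1}$.

A $1$-bounded kernel of operator norm $\rho$ has box form at least $\rho^4$. Fixing two of the four variables in that box form shows that the kernel has correlation at least $\rho^4$ with a product of two $1$-bounded functions. So by Step 3 there are $1$-bounded functions $u(X_0)$ and $v(X_L)$, also depending on the skeleton, with $\E[\Psi uv]>0$. The function $u$ is unaffected by $K$, and $v$ is unaffected by $K'$. Two applications of Cauchy--Schwarz give $\Box(\Psi;K,K')\ge\E[\Psi uv]^4>0$.

The kernel $K$ keeps $v_0$. Consider the mode sequences with one $\mathsf{free}$ position and all other positions in mode $\mathsf{step}$. They show that $K$ can replace any backtrack $(s,s)$ by any other backtrack at the same vertex. It can also replace the last edge by any edge at $v_{L-1}$. These moves turn a final segment $(s,s,\dots,s)$ into $(s',s',\dots,s')$, for any edge $s'$ at the vertex where the segment starts. Working backwards from the end, we can therefore turn any walk into the repetition of any chosen edge at $v_0$. So the communicating classes of $K$ are the classes of $v_0$. By symmetry, those of $K'$ are the classes of $v_L$. Claim~\ref{claim:dominate} now gives (ii).
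\end{proof}

\subsection{Proof of Theorem~\ref{thm:inverse}}

\begin{lem}\label{lem:structured}
Let $\ell\wedge r$ be constant and let $f$ be $(\ell,r)$-structured. Then $\E[f\chi uv]\ne0$ for some product function $\chi$ and some bounded $u\in\cI(\ell)$ and $v\in\cI(r)$.
\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:walk}. Write the walk as $(s,p)$, where $s$ is its first edge, and let $o$ be its last vertex. We obtain a function $f(s)U(p)$ which is $(r(s),o)$-structured. The labels $r(s)$ and $o$ are independent, so their common part is constant.

We may thus apply Lemma~\ref{lem:walk} again, this time on the alphabet of pairs $(s,p)$, keeping the end $o$ and extending at $r(s)$. Write the new walk as $((s,p),p')$, with last vertex $o'$. Then $o'$ is independent of $(s,p)$, and
\[
G:=f(s)U(p)V(p')
\]
is $(o,o')$-structured for a bounded $V$.

Refine both labels to the pair $(o,o')$. This only increases the box form, so we can fix the words $o,o'$ in such a way that $G$ is structured for constant labels on the resulting product space. Since $(o,o')$ is independent of $s$, the word $s$ still has law $\mu^n$. Since the walks have full support, in each factor of this space we have
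\[
(s,p)\wedge p'=r(s),\qquad s\wedge p=\ell(s).
\]
Claim~\ref{claim:base} gives $\E[f(s)U(p)V(p')\chi h]\ne0$ with $h\in\cN$.

We first remove $p'$. Note that $fU\in\cI((s,p))$ and $Vh\in\cI(p')$. By Lemma~\ref{lem:two}(b), $\chi=\chi_1(s,p)\chi_2(p')\chi_0$ with $\chi_0$ small. Replace $Vh\chi_2\chi_0\in\cI(p')$ by its projection $v$ to $\cI((s,p))$. By Lemma~\ref{lem:two}(a), $v\in\cI(r)$, and
\[
\E[f(s)\,U(p)\,\chi_1(s,p)\,v]\ne0 .
\]
Next we remove $p$. Here $fv\in\cI(s)$ and $U\in\cI(p)$. The same two steps give a product function $\chi_3(s)$ and a bounded $u\in\cI(\ell)$ with $\E[f(s)\chi_3(s)uv]\ne0$.

The functions $u,v$ are still defined on the large space. In each coordinate, write $(p,p')$ as a function of $s$ and a finite seed independent of $s$. Resampling $s$ with $\ell$ and the seed fixed is a smaller move than resampling everything with $\ell$ fixed. Hence $u\in\cI(\ell)$ as a function of $s$, for almost every word of seeds. Likewise $v\in\cI(r)$. Fix a word of seeds for which the correlation is nonzero.
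\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:inverse}]
Suppose that the theorem fails for $\delta=1/k$, for every $k$, and take the ultraproduct of the counterexamples. Then $\E[f_1f_2f_3]\ne0$. The same is true with $f_1$ replaced by its real part or by its imaginary part; call that part $f$.

Let $K$ resample a letter of $\Omega_1$ given $y_3$, and let $K'$ resample it given $y_2$. Their communicating classes are the classes of $a$ and $b$. Split the coordinates into $\alpha$ and $\beta$, and condition on $y_3$ in $\alpha$ and on $y_2$ in $\beta$. Then $f_3$ depends only on the letters in $\beta$, and $f_2$ only on those in $\alpha$. Two applications of Cauchy--Schwarz give
\[
\Box(f;K,K')\ge|\E[ff_2f_3]|^4>0 .
\]
So $f$ is $(a,b)$-structured, by Claim~\ref{claim:dominate}. The label $a\wedge b$ is constant, since $P$ is indecomposable.

By Lemma~\ref{lem:structured}, $f$ correlates with some $\chi uv$. This family is closed under conjugation, so $f_1$ also correlates with one of its members. We may replace $u,v$ by $T^a_{\delta_0}u$ and $T^b_{\delta_0}v$ for some $\delta_0>0$. For $\delta<\delta_0$, these are images of $1$-bounded functions under $T^a_\delta$ and $T^b_\delta$. This contradicts the choice of the counterexamples.
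\end{proof}

Let $\cY_1$ be the $\sigma$-algebra on the ultraproduct of the $\Omega_1^n$ which is generated by the product functions, $\cI(a)$ and $\cI(b)$. Define $\cY_2$ and $\cY_3$ symmetrically. Applying the theorem to each $f_i-\E[f_i\mid\cY_i]$ in turn, we see that for indecomposable $P$ and bounded $f_i$,
\begin{equation}\label{eq:characteristic}
\E[f_1f_2f_3]=\E\Big[\prod_{i=1}^3\E[f_i\mid\cY_i]\Big].
\end{equation}

\section{Removal and stability results}\label{sec:repair}

We now describe the joint law of $\cY_1,\cY_2,\cY_3$ by independent features. The features are chosen so that the relations among them hold on every edge, rather than on almost every edge. A small random perturbation of the features then moves all edges into general position at once.

\subsection{Gaussians and characters}

Suppose that each coordinate has a \emph{type} $\alpha$ from a finite list, and that the type determines its factor. Let $V^\alpha$ be the real functions of mean zero on that factor. An \emph{array} $\lambda$ of type $(\alpha_1,\dots,\alpha_d)$ is an internal real function of finite $\ell^2$ norm on the tuples $j_1<\dots<j_d$ of coordinates having those types. It defines a random vector $\gamma_\lambda\in V^{\alpha_1}\otimes\dots\otimes V^{\alpha_d}$ by
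\[
\langle\gamma_\lambda(y),v_1\otimes\dots\otimes v_d\rangle=\sum_{j_1<\dots<j_d}\lambda(j_1,\dots,j_d)\,v_1(y_{j_1})\cdots v_d(y_{j_d}).
\]
Note that $\E[\langle\gamma_\lambda,v\rangle\langle\gamma_{\lambda'},v'\rangle]=\langle\lambda,\lambda'\rangle\langle v,v'\rangle$, and that arrays of different types give uncorrelated vectors. A \emph{flattening} of $\lambda$ is a matrix obtained by dividing the $d$ indices into a nonempty set of row indices and a nonempty set of column indices. We call $\lambda$ \emph{spread} if all its entries, and the operator norms of all its flattenings, are infinitesimal.

Fixing the word $e(y)$ of a label gives a space of this kind, in which the type of $j$ is $e(y_j)$. An \emph{$e$-address} is an internal map from such words to coordinates. An \emph{$e$-array} is an internal family of arrays indexed by these words, whose norm has a square-integrable standard part. It is spread if almost all of its members are. When $e$ is constant, we speak of \emph{global} coordinates and arrays.

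\begin{lem}\label{lem:spread}\leavevmode
\begin{enumerate}
\item[(a)] For spread arrays $\lambda$, the vectors $\gamma_\lambda$ are jointly Gaussian, and they are independent of any finitely many letters.
\item[(b)] $\cI(e)$ is generated by the functions of the word $e(y)$, the letters at $e$-addresses, and the vectors $\gamma_\lambda$ for spread $e$-arrays $\lambda$.
\item[(c)] Let $\lambda$ be a spread global array, and let $J\subseteq[d]$ be nonempty. For $p\notin J$, let $v_p$ be a function of $e$ with mean zero. For $p\in J$, fix a value $\alpha_p$ of $e$. Then there is a spread $e$-array $\lambda'$ such that
\[
\langle\gamma_\lambda,v_1\otimes\dots\otimes v_d\rangle=\Big\langle\gamma_{\lambda'},\bigotimes_{p\in J}v_p\Big\rangle
\]
for all $v_p\in V^{\alpha_p}$, $p\in J$, extended by zero outside the class $\alpha_p$.
\end{enumerate}
\end{lem}

The proof is in Appendix~\ref{app:spread}. We call the $e$-arrays in part (c) \emph{inherited}. Given the word $e(y)$, each coordinate of a global vector $\gamma_\lambda$ is a constant plus a finite sum of coordinates of inherited ones.

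Next we separate the product functions from $\cN$. Let $\T=\mathbb R/\mathbb Z$, and let $\bT$ be the ultraproduct of the groups $\T^n$. The elements $\xi$ with $\sum_j\|\xi_j\|_\T^2$ finite form a divisible subgroup $\bT_0$. Hence $\bT=\bT_0\oplus\bD$ for some subgroup $\bD$, which we fix. A map $\xi:\Sigma\to\bT$ defines the product function
\[
\chi_\xi(y)=\exp\Big(2\pi i\sum_j\xi(y_j)_j\Big).
\]
If $\xi$ takes values in $\bD$, we call $\chi_\xi$ a \emph{character}. Every product function is a character times a small product function. Lemma~\ref{lem:two}(b), applied with constant labels, shows that
\begin{equation}\label{eq:orthogonal}
\chi_\xi\perp\cN\quad\text{whenever $\xi:\Sigma\to\bD$ is not constant.}
\end{equation}

\subsection{A product model}

A \emph{model} is a probability space $(X,m)$ together with three maps $p_1,p_2,p_3$. The space is a countable product, the maps act factor by factor, and the factors are of the following kinds:
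\begin{itemize}
\item finite probability spaces of full support, on which the $p_i$ are labels;
\item finite-dimensional standard Gaussian spaces, on which the $p_i$ are orthogonal projections;
\item one compact metrizable abelian group with Haar measure, on which the $p_i$ are quotient maps.
\end{itemize}

\begin{lem}\label{lem:model}
Let $P$ be indecomposable, and for each $i$ fix countably many $\cY_i$-measurable sets. There are a model, a random variable $\omega$ independent of the edge $z$, and a map $\Phi(z,\omega)\in X$ with the following properties.
\begin{enumerate}
\item[(i)] $\Phi$ has law $m$.
\item[(ii)] Each of the given $\cY_i$-measurable sets agrees almost everywhere with $\{p_i\Phi\in B\}$ for some Borel set $B$.
\item[(iii)] Fix a typical $\omega$, finitely many finite or Gaussian factors, and finitely many characters of the group factor. There are maps $\Phi_k:R^{n_k}\to X$ whose ultralimit agrees almost everywhere with $\Phi(\cdot,\omega)$ on these factors and characters, and such that $p_i\Phi_k(z)$ depends only on $y_i$, as $z$ ranges over all edges.
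\end{enumerate}
\end{lem}

\begin{proof}
\emph{Global factors.} We use three kinds of global features of $z$.
\begin{itemize}
\item The letters $z_j\in R$, for $j$ in a countable set of coordinates.
\item The vectors $\gamma_\lambda(z)\in V^{\otimes d}$, for $\lambda$ in a countable orthonormal family of spread global arrays of each degree $d$. Here $V$ is the space of mean-zero functions on $R$. The map $p_i$ projects to $V_i^{\otimes d}$, where $V_i\subseteq V$ consists of the functions of $y_i$.
\item The values $\chi_\xi(z)$ for $\xi\in\Lambda$. Here $\bD'$ is a countable subgroup of $\bD$, and $\Lambda$ is the group of maps $R\to\bD'$ which vanish at a fixed letter. These values form a point of the dual group $\widehat\Lambda$. The map $p_i$ restricts it to those $\xi$ which depend only on $y_i$.
\end{itemize}
By Lemma~\ref{lem:spread}(a) and (\ref{eq:orthogonal}), these features have the required product law. We will enlarge the countable sets as needed.

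The given sets are measurable with respect to countably many characters, which we add to the global features, and countably many functions in the algebras $\cI(a),\cI(b),\cI(c)$ of the vertices. We treat the label $a$, which is seen by $y_1$ and $y_3$. The other two labels are treated in the same way.

\emph{Local factors at $a$.} By Lemma~\ref{lem:spread}(b), we must account for countably many functions of the word $a$, countably many $a$-addresses, and countably many spread $a$-arrays.

An address equals a global coordinate with positive probability for only countably many coordinates. Add these to the global features, and declare the address \emph{absent} on the corresponding events. Also declare it absent where it repeats an earlier address. Finally, split it according to the type of the coordinate it points to. A present address now differs almost surely from any given global coordinate.

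The $a$-arrays of a given type form a Hilbert module over the bounded functions of $a$. Subtract from each of our arrays its projection to the closed submodule generated by all inherited arrays. This projection involves only countably many inherited arrays, whose global arrays we add to the global features. The remainder is still spread. It is orthogonal, for almost every $a$, to each inherited array. Apply Gram--Schmidt to the remainders for each $a$, and declare an array absent where it becomes zero.

The \emph{local features} are the letters of $z$ at these addresses and the vectors $\gamma_\lambda(z)$ for these arrays. Where a feature is absent, we use instead an independent sample of the same law, supplied by $\omega$. For $i=1,3$, the map $p_i$ takes the $y_i$ component of a letter, and projects a vector to the tensor product of the subspaces of functions of $y_i$. The map $p_2$ is trivial on these factors.

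Apply Lemma~\ref{lem:spread}(a) given $a$. It shows that the local features have a product law which does not depend on $a$, and that they are independent of any finitely many global letters and global Gaussians. By Lemma~\ref{lem:spread}(b), they are therefore independent of $(a,\cN)$.

Encode all the functions of $a$ used so far, including the coefficients and the events of absence, in one real random variable $w$. Let $\mathcal K$ be generated by $\cN$ and the characters which depend only on $a$. For a bounded function $h$ of $a$, (\ref{eq:orthogonal}) gives
\[
\E[h\mid\mathcal K]=\sum_\xi\chi_\xi\,\E[h\overline{\chi_\xi}\mid\cN],
\]
where $\xi$ runs over the $\bD$-valued functions of $a$, modulo constants. The projection to $\cN$ is a limit of noise operators, so it preserves functions of $a$. Hence the conditional law of $w$ given $\mathcal K$ is determined by countably many global features of the word $a$. Add these to the global features. They are determined by $p_1$ and also by $p_3$.

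Let $U$ be the conditional quantile of $w$ given these features, with ties broken using $\omega$. Then $U$ is uniform on $[0,1]$ and independent of $\mathcal K$. Moreover, $w$ is a Borel function of $U$ and of those features. We take the binary digits of $U$ as further factors, retained by $p_1$ and $p_3$ and forgotten by $p_2$.

Let $\Xi_a$ consist of $U$ and the local features. It has a product law and is independent of $\mathcal K$. Define $\Xi_b$ and $\Xi_c$ likewise, using independent parts of $\omega$. Let $\Phi$ consist of the global features and $\Xi_a,\Xi_b,\Xi_c$. Property (ii) holds by construction and Lemma~\ref{lem:spread}(c).

\emph{Independence.} Let $\varphi_a,\varphi_b,\varphi_c$ be bounded functions of $\Xi_a,\Xi_b,\Xi_c$, with $\E\varphi_a=0$. Let $h\in\cN$ be bounded, and let $\chi_\xi$ be a character of the edge. By symmetry, (i) follows once we show that
\[
\E[\chi_\xi h\varphi_a\varphi_b\varphi_c]=0 .
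\]
Average over $\omega$. Then $\varphi_a$ becomes a function $h_a\in\cI(a)$ with $\E[h_a\mid\mathcal K]=0$. Since $b$ and $c$ are functions of $y_2$, the product $h\varphi_b\varphi_c$ becomes a function $H\in\cI(y_2)$.

Suppose that $\E[\chi_\xi h_aH]\ne0$. By Lemma~\ref{lem:two}(b), $\xi$ is the sum of a function of $a$, a function of $y_2$, and a $\bT_0$-valued function. Projecting to $\bD$ gives $\xi=\xi'+\xi''$, where $\xi'$ and $\xi''$ are $\bD$-valued functions of $a$ and of $y_2$. The label $a\wedge y_2$ is constant, because $P$ is indecomposable. So Lemma~\ref{lem:two}(a) gives
\[
\E[\chi_{\xi'}h_a\mid\cI(y_2)]=\E[\chi_{\xi'}h_a\mid\cN]=0 .
\]
As $\chi_{\xi''}H\in\cI(y_2)$, this is a contradiction.

\emph{Finite versions.} Fix $\omega$. Choose internal representatives for the finitely many coordinates, addresses, arrays, digits and events of absence in question. The local ones are functions of the relevant word $a$, $b$ or $c$. The defining formulas then give features of every edge, and the image of each feature under $p_i$ depends only on $y_i$. Give all other finite and Gaussian factors constant values.

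The chosen characters involve a finitely generated subgroup of $\bD'$. This subgroup is finitely presented. So for almost all $k$, representatives of its generators define a homomorphism from it to $\T^{n_k}$. Since $\T^{n_k}$ is divisible, this extends to a homomorphism $\iota_k:\bD'\to\T^{n_k}$. Send $z$ to the point $\xi\mapsto\sum_j\iota_k(\xi(z_j))_j$ of $\widehat\Lambda$. Its image under $p_i$ depends only on $y_i$. This proves (iii).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:repair}}

We first define a random perturbation $x\mapsto x^\eta$ of a model. It depends on an integer $s$, and $\eta$ denotes all of its randomness.
\begin{itemize}
\item Keep the first $s$ finite factors, and replace the others by fresh samples.
\item In each of the first $s$ Gaussian factors, replace $x$ by $\rho x+\sqrt{1-\rho^2}\,x'$, where $\rho=1-1/s$ and $x'$ is fresh. Replace the other Gaussian factors by fresh samples.
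\item In the group, add a random element whose density is a trigonometric polynomial. Choose these densities to converge weakly to the point mass at $0$ as $s\to\infty$.
\end{itemize}

\begin{claim}\label{claim:perturb}\leavevmode
\begin{enumerate}
\item[(a)] For every $x\in X$, the law of $x^\eta$ is absolutely continuous with respect to $m$.
\item[(b)] $p_i(x^\eta)$ is a function of $p_i(x)$ and $\eta$.
\item[(c)] For a Borel set $B$, the function $K_s\mathbf 1_B(p_ix):=\Pr_\eta[p_i(x^\eta)\in B]$ depends continuously on finitely many finite and Gaussian factors and finitely many characters. It tends to $\mathbf 1_B$ in $L^1$ as $s\to\infty$.
\end{enumerate}
\end{claim}

\begin{proof}
Parts (a) and (b), and the first assertion of (c), are checked factor by factor. The perturbation preserves $m$, so $K_s$ is a contraction of $L^1$. Also $x^\eta\to x$ in probability, so $K_sh\to h$ for bounded continuous $h$. Such functions are dense in $L^1$.
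\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:repair}]
Assume first that $P$ is indecomposable. Suppose that the theorem fails for some $\epsilon$ and for every $\delta=1/k$. Let $f_i$ be the ultralimits of the counterexamples $f_{i,k}$. Then $(f_1,f_2,f_3)\in Q$ almost surely.

For $w\in W_i$, consider the set on which $\Pr[f_i=w\mid\cY_i]>0$. Apply Lemma~\ref{lem:model} to these sets, and let $B_{i,w}$ be the corresponding Borel sets. Almost surely $p_i\Phi\in B_{i,f_i(y_i)}$. In particular, the sets $B_{i,w}$, $w\in W_i$, cover almost everything. If $(w_1,w_2,w_3)\notin Q$, then (\ref{eq:characteristic}) shows that $\bigcap_ip_i^{-1}B_{i,w_i}$ is null. Thus $m$-almost every $x$ is \emph{good}, in the following sense:
\begin{quote}
each $p_ix$ lies in some $B_{i,w}$, and every triple $(w_1,w_2,w_3)$ with $p_ix\in B_{i,w_i}$ for all $i$ belongs to $Q$.
\end{quote}

By Claim~\ref{claim:perturb}(c), we can choose $s$, and then a typical $\omega$, such that
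\begin{equation}\label{eq:close}
\sum_{i=1}^3\E\big[1-K_s\mathbf 1_{B_{i,f_i(y_i)}}(p_i\Phi)\big]<\epsilon .
\end{equation}
The functions $K_s\mathbf 1_{B_{i,w}}$ involve only finitely many factors and characters. Take the maps $\Phi_k$ from Lemma~\ref{lem:model}(iii) for these. By continuity, for almost all $k$ the inequality (\ref{eq:close}) holds on the finite space $R^{n_k}$, with $f_{i,k}$ and $\Phi_k$ in place of $f_i$ and $\Phi$. Fix such a $k$.

There are only finitely many edges in $R^{n_k}$. By Claim~\ref{claim:perturb}(a), for almost every $\eta$ the points $\Phi_k(z)^\eta$ are good for \emph{all} edges $z$. By Claim~\ref{claim:perturb}(b), the point $p_i(\Phi_k(z)^\eta)$ is a function of $y_i$. If this point lies in $B_{i,f_{i,k}(y_i)}$, put $g_i(y_i)=f_{i,k}(y_i)$. Otherwise let $g_i(y_i)$ be any $w$ for which it lies in $B_{i,w}$.

Then $(g_1,g_2,g_3)$ maps every edge into $Q$. The expectation over $\eta$ of $\sum_i\mu_i^{n_k}(g_i\ne f_{i,k})$ is less than $\epsilon$, by (\ref{eq:close}). Some choice of $\eta$ therefore contradicts the choice of $f_{i,k}$.

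Now let $P$ be arbitrary, with indecomposable pieces $P_1,\dots,P_q$. The product $P^\times=P_1\otimes\dots\otimes P_q$ is again a distribution on triples. It is indecomposable, since its components can be changed one at a time. Let $\delta_0$ be the constant for $P^\times$, $Q$ and $\epsilon/6$, and put $\delta=\min(\epsilon\delta_0/2,\,1/2)$.

Each vertex of an edge determines the word $\kappa\in[q]^n$ of pieces used by that edge. So we may correct the functions separately for each $\kappa$. The words $\kappa$ on which the conditional error exceeds $\delta_0$ have probability at most $\epsilon/2$. On these, let $(g_1,g_2,g_3)$ be a constant element of $Q$.

For any other $\kappa$, regard the $f_i$ as functions for $(P^\times)^n$ which read only component $\kappa_j$ of coordinate $j$, and correct them there. Then fix all unread components according to a random edge. The resulting functions are still exact, and the expected sum of their distances from the $f_i$ is at most $\epsilon/2$. Choose an edge which attains this bound.
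\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:removal} and~\ref{cor:clique}]
Apply Theorem~\ref{thm:repair} to $f_i=\mathbf 1_{A_i}$ and $Q=\{0,1\}^3\setminus\{(1,1,1)\}$. Delete from $A_i$ the points where $g_i=0$. This proves Corollary~\ref{cor:removal}.

For Corollary~\ref{cor:clique}, let $P$ be uniform on the triples $((a,b),(b,c),(a,c))$ with $a,b,c\in[t]$ distinct. Then $R^n$ is the set of ordered triangles of $K_t^n$, and $\mu_i^n$ is uniform on its oriented edges. Let each $A_i$ be the set of oriented edges of the subgraph, and apply Corollary~\ref{cor:removal} with $\epsilon/6$. Delete an edge of the subgraph whenever one of its orientations was deleted from some $A_i$.
\end{proof}

\begin{thebibliography}{BKLM26}

\bibitem[ADFS04]{ADFS04} N.~Alon, I.~Dinur, E.~Friedgut, and B.~Sudakov. Graph products, Fourier analysis and spectral techniques. \emph{Geom. Funct. Anal.} 14 (2004).

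\bibitem[AF25]{AF25} Y.~Alekseev and Y.~Filmus. Approximate polymorphisms of predicates. arXiv:2506.12155.

\bibitem[BKLM24]{BKLM24} A.~Bhangale, S.~Khot, Y.~P. Liu, and D.~Minzer. On approximability of satisfiable $k$-CSPs: VI. arXiv:2411.15133.

\bibitem[BKLM26]{BKLM26} A.~Bhangale, S.~Khot, Y.~P. Liu, and D.~Minzer. A counting lemma for somewhat restricted 3-APs. arXiv:2608.17365.

\bibitem[BKM24]{BKM24} A.~Bhangale, S.~Khot, and D.~Minzer. On approximability of satisfiable $k$-CSPs: IV. STOC 2024.

\bibitem[BKM25]{BKM25} A.~Bhangale, S.~Khot, and D.~Minzer. On approximability of satisfiable $k$-CSPs: V. STOC 2025.

\bibitem[Bra17]{Bra17} J.~Brakensiek. Vertex isoperimetry and independent set stability for tensor powers of cliques. arXiv:1702.04432.

\bibitem[CFZ14]{CFZ14} D.~Conlon, J.~Fox, and Y.~Zhao. Extremal results in sparse pseudorandom graphs. \emph{Adv. Math.} 256 (2014).

\bibitem[DFR08]{DFR08} I.~Dinur, E.~Friedgut, and O.~Regev. Independent sets in graph powers are almost contained in juntas. \emph{Geom. Funct. Anal.} 18 (2008).

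\bibitem[dlPG99]{dlPG99} V.~H. de la Pe\~na and E.~Gin\'e. \emph{Decoupling: From Dependence to Independence}. Springer, 1999.

\bibitem[DS14]{DS14} A.~De and R.~Servedio. Efficient deterministic approximate counting for low-degree polynomial threshold functions. STOC 2014; arXiv:1311.7178.

\bibitem[ES12]{ES12} G.~Elek and B.~Szegedy. A measure-theoretic approach to the theory of dense hypergraphs. \emph{Adv. Math.} 231 (2012).

\bibitem[FGL21]{FGL21} Y.~Filmus, K.~Golubev, and N.~Lifshitz. High dimensional Hoffman bound and applications in extremal combinatorics. \emph{Algebr. Comb.} 4 (2021); arXiv:1911.02297.

\bibitem[FR18]{FR18} E.~Friedgut and O.~Regev. Kneser graphs are like Swiss cheese. \emph{Discrete Analysis} 2018:2.

\bibitem[Gre05]{Gre05} B.~Green. A Szemer\'edi-type regularity lemma in abelian groups, with applications. \emph{Geom. Funct. Anal.} 15 (2005).

\bibitem[MOO10]{MOO10} E.~Mossel, R.~O'Donnell, and K.~Oleszkiewicz. Noise stability of functions with low influences: invariance and optimality. \emph{Ann. of Math.} 171 (2010).

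\bibitem[NP05]{NP05} D.~Nualart and G.~Peccati. Central limit theorems for sequences of multiple stochastic integrals. \emph{Ann. Probab.} 33 (2005).

\bibitem[PT05]{PT05} G.~Peccati and C.~A. Tudor. Gaussian limits for vector-valued multiple stochastic integrals. \emph{S\'eminaire de Probabilit\'es XXXVIII} (2005).

\bibitem[RS78]{RS78} I.~Z. Ruzsa and E.~Szemer\'edi. Triple systems with no six points carrying three triangles. \emph{Colloq. Math. Soc. J\'anos Bolyai} 18 (1978).

\end{thebibliography}

\appendix

\section{Proof of Lemma~\ref{lem:two}}\label{app:two}

Fix $0<\delta<1$. On one coordinate, put
\[
S=(1-\delta)\mathrm{Id}+\delta\,\E[\,\cdot\mid e],\qquad S'=(1-\delta)\mathrm{Id}+\delta\,\E[\,\cdot\mid e'].
\]
The constants below depend only on $\delta$ and the list of factors.

\begin{proof}[Proof of part (a)]
The operator $S'S$ fixes the functions of $e\wedge e'$ and preserves their orthogonal complement. A vector whose norm is preserved by $S'S$ is a function of both $e$ and $e'$. So on the complement, the norm is at most $1-\tau$ for some $\tau>0$. Hence $T^{e'}_\delta T^e_\delta$ has norm at most $(1-\tau)^d$ on the part of $(e\wedge e')$-degree $d$. It follows that $T^{e'}_\delta T^e_\delta h\in\cI(e\wedge e')$. Now let $\delta\to0$.
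\end{proof}

\begin{proof}[Proof of part (b)]
Choose $\delta$ such that $\E[\chi\cdot T^e_\delta h\cdot T^{e'}_\delta h']\ne0$. For a class $w$ of $e\wedge e'$, let $N_j(w)$ be the norm of $S'\chi_jS$ on the functions on $w$. Let $d_j(w)$ be the uniform distance on $w$ from $\chi_j$ to the set of products $\varphi(e)\varphi'(e')$ of unimodular functions. We claim that $N_j(w)\le1-\tau d_j(w)^2$ for some $\tau>0$.

Let $x$ be a unit vector with $\|S'\chi_jSx\|_2\ge1-\eta$. Since $S$ nearly preserves the norm of $x$, the vector $x$ is within $O(\sqrt\eta)$ of a function $x_1$ of $e$. Similarly, $\chi_jx_1$ is within $O(\sqrt\eta)$ of a function $x_2$ of $e'$. Thus $|x_1|=|x_2|+O(\sqrt\eta)$ at every letter. The class is connected, so both moduli equal $1+O(\sqrt\eta)$. For small $\eta$ this gives $\chi_j=x_2/x_1+O(\sqrt\eta)$, and hence $d_j(w)=O(\sqrt\eta)$. For larger $\eta$ this bound is trivial. The claim follows.

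Conditioning on the word $e\wedge e'$ now gives
\[
\big|\E[\chi\cdot T^e_\delta h\cdot T^{e'}_\delta h']\big|\le\|h\|_\infty\|h'\|_\infty\prod_j\E_wN_j(w)\le\|h\|_\infty\|h'\|_\infty\exp\Big(-\tau'\sum_{j,w}d_j(w)^2\Big)
\]
for some $\tau'>0$. So the sum in the exponent is finite. In each coordinate, combine the optimal functions $\varphi,\varphi'$ from the different classes. This gives the two product functions, and the remaining factor is small.
\end{proof}

\section{Proof of Lemma~\ref{lem:spread}}\label{app:spread}

By hypercontractivity, the polynomials below have bounded fourth moments. So taking standard parts preserves their $L^2$ norms.

\begin{proof}[Proof of part (a)]
We use two known theorems. The invariance principle \cite{MOO10} concerns multilinear polynomials of bounded degree and norm, on finite spaces whose atoms are bounded below. It says that if all influences tend to zero, then the limit law is unchanged when the orthonormal functions of each letter are replaced by independent standard Gaussians. The fourth moment theorem \cite{NP05,PT05} concerns finitely many multiple Wiener--It\^o integrals with convergent covariances. It says that they are asymptotically jointly Gaussian if all nontrivial self-contractions of their kernels tend to zero.

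For a spread array, the squared norm of the entries which involve a given coordinate is infinitesimal. So the invariance principle applies to every linear combination of the variables $\langle\gamma_\lambda,v\rangle$. After the replacement, each variable is a multiple integral. Each nontrivial contraction of its symmetrized kernel is a sum of boundedly many products of two flattenings. Such a product has Hilbert--Schmidt norm at most the operator norm of one flattening times the Hilbert--Schmidt norm of the other, which is infinitesimal. This proves joint Gaussianity.

Deleting all terms which involve finitely many given coordinates changes $\gamma_\lambda$ infinitesimally. This gives the independence.
\end{proof}

\begin{proof}[Proof of part (b)]
Let $\mathcal G$ be the $\sigma$-algebra generated by the listed functions. Clearly $\mathcal G\subseteq\cI(e)$. Conversely, a function of bounded $e$-degree is a function of $e$ plus a finite sum of terms $\langle\gamma_\lambda,v\rangle$. So it is enough to show that $\gamma_\lambda$ is $\mathcal G$-measurable for every $e$-array $\lambda$. We use induction on the degree $d$.

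Among the $e$-arrays of a given type, those with this property form a closed subspace $\mathcal M$ which contains the spread ones. We show that an array $\lambda$ which is not spread is not orthogonal to $\mathcal M$. Then any array orthogonal to $\mathcal M$ is spread, hence lies in $\mathcal M$, hence is zero. All choices below are made internally, as functions of the word $e$, on a set of words of positive measure.

If $d=1$, then $\lambda$ has a non-infinitesimal entry. Its position is an $e$-address, and the unit vector at that position lies in $\mathcal M$.

If $d\ge2$, then some flattening has non-infinitesimal norm. So $\langle\lambda,\lambda_1\otimes\lambda_2\rangle\ge\tau>0$, for unit arrays $\lambda_1,\lambda_2$ on two complementary sets of indices. Give each coordinate a mass equal to the sum of the squared entries of $\lambda_1$ which involve it. Divide the coordinates into $O(d/\eta)$ intervals, each of which is a single point or has mass at most $\eta$.

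Consider the entries of $\lambda_1\otimes\lambda_2$ in which an index of $\lambda_1$ and an index of $\lambda_2$ lie in the same interval. If the interval is a point, then $\lambda$ vanishes at these entries. The remaining such entries have total squared norm at most $d\eta$. Take $d\eta<\tau^2/4$. Then we can restrict each of the $d$ indices to one interval, with no interval shared between $\lambda_1$ and $\lambda_2$, so that the restriction $\lambda_1'\otimes\lambda_2'$ still has a non-infinitesimal inner product with $\lambda$.

The intervals determine the order between the indices of $\lambda_1'$ and those of $\lambda_2'$. So $\lambda_1'\otimes\lambda_2'$ is supported on increasing tuples, and
\[
\gamma_{\lambda_1'\otimes\lambda_2'}=\gamma_{\lambda_1'}\otimes\gamma_{\lambda_2'}
\]
up to the order of the tensor factors. By induction, $\lambda_1'\otimes\lambda_2'\in\mathcal M$.
\end{proof}

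\begin{proof}[Proof of part (c)]
The array $\lambda'$ is obtained from
\[
\widetilde\lambda\big((j_p)_{p\in J}\big)=\sum_{(j_p)_{p\notin J}}\lambda(j_1,\dots,j_d)\prod_{p\notin J}v_p(y_{j_p})
\]
by restricting each index $j_p$, $p\in J$, to the coordinates of type $\alpha_p$. Restriction does not increase entries or operator norms. So it suffices to show that $\widetilde\lambda$ is almost surely spread.

If $|J|=1$, hypercontractivity bounds $\sum_j\E\widetilde\lambda(j)^4$ by a constant times $\sum_jm_j^2$, where $m_j$ is the sum of the squared entries of $\lambda$ which involve $j$. This is infinitesimal.

If $|J|\ge2$, fix a flattening of $\widetilde\lambda$, and let $\|\cdot\|_4$ be the Schatten norm. By the decoupling inequality for $U$-statistics \cite[Theorem 3.1.1]{dlPG99}, we lose only a constant factor in $\E\|\widetilde\lambda\|_4^4$ by using an independent copy of $y$ for each $p\notin J$. For independent bounded variables $x_j$ of mean zero, expanding the trace gives
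\[
\E\Big\|\sum_jx_jM_j\Big\|_4^4\le C\Big(\Big\|\sum_jM_jM_j^*\Big\|_\HS^2+\Big\|\sum_jM_j^*M_j\Big\|_\HS^2\Big).
\]
The two terms on the right are the fourth powers of the Schatten norms of the matrices obtained by making $j$ a column index or a row index. Apply this once for each $p\notin J$. We find that $\E\|\widetilde\lambda\|_4^4$ is at most a constant times the sum of $\|M\|_4^4$ over the flattenings $M$ of $\lambda$. Each of these is at most $\|M\|_\op^2\|M\|_\HS^2$, which is infinitesimal.
\end{proof}

\end{document}
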